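\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\tM}{\widetilde M}
\newcommand{\D}{\mathcal D}
\newcommand{\Lie}{\mathcal L}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\seq}[1]{\langle#1\rangle}

\begin{document}
\title{Stability estimates for the anisotropic wave equation\\ on non-trapping manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every compact non-trapping Riemannian manifold of dimension $n\geq2$, the dynamical Dirichlet-to-Neumann map determines the potential, the conformal factor, and the whole metric up to isometry, with H\"older stability. Any exponent less than one is allowed, under a priori bounds on sufficiently many derivatives. Nothing is assumed about conjugate points, convexity of the boundary or the geodesic ray transform. We also show that the exponent one is not allowed, and that on a surface with trapped geodesics every H\"older estimate can fail.
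\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the stable recovery of the coefficients of a wave equation from boundary measurements. Let $M$ be a smooth compact connected manifold of dimension $n\ge2$ with non-empty boundary. Given a smooth metric $g$ and a bounded real potential $q$, consider
\begin{equation}\label{ibvp}
\begin{cases}
(\p_t^2-\Delta_g+q)u=0&\text{in }(0,T)\times M,\\
u(0,\cdot)=\p_tu(0,\cdot)=0&\text{in }M,\\
u=f&\text{on }(0,T)\times\p M.
\end{cases}
\end{equation}
We regard the Dirichlet-to-Neumann map $f\mapsto\p_\nu u$ as the bilinear form
$$\Lambda_{g,q}(f,f')=\int_0^T\!\!\int_{\p M}\p_\nu u\,f'\,d\sigma_g\,dt .$$
It does not change when $(g,q)$ is pulled back by a diffeomorphism that fixes $\p M$ pointwise.

For large $T$ this is the only obstruction to uniqueness, by the boundary control method of Belishev and Kurylev \cite{Be,BK}; see also \cite{KKL,KOP}. In general geometry the known modulus of continuity is doubly logarithmic \cite{BILL}; see also \cite{FO}.

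H\"older estimates have required geometric assumptions. For potentials in Euclidean space they go back to Sun \cite{Sun}, and Bao and Yun \cite{BY} obtained exponents close to one. Bellassoued and Dos Santos Ferreira \cite{BD} treated potentials, and conformal factors close to $1$, on simple manifolds. Stefanov and Uhlmann \cite{SU98,SU05} recovered metrics close to the Euclidean one or to a generic simple one, and Montalto \cite{Mo} included lower order terms.

Beyond simple metrics, Bao and Zhang \cite{BZ} considered sound speeds under conditions on the caustics, and Stefanov, Uhlmann and Vasy \cite{SUV} did so under a convex foliation condition. Arnaiz and Guillarmou \cite{AG} recovered potentials and conformal factors on manifolds with convex boundary, hyperbolic trapped set and no conjugate points, from measurements in infinite time.

These works rely on the geodesic ray transform or on the lens data. That route is closed in general: on a non-trapping surface with interior conjugate points the ray transform has no H\"older stable inverse \cite[Theorem 6.9]{KRS}. Here we use backscattered waves instead, and we need only assume that geodesics leave the manifold.

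\subsection{Weak solutions of the wave equation}

Let $f\in H^1((0,T)\times\p M)$ vanish at $t=0$. Then \eqref{ibvp} has a unique solution in $C([0,T];H^1)\cap C^1([0,T];L^2)$, and $f\mapsto\p_\nu u$ is bounded from $H^1$ to $L^2$; see \cite[Lemma 1.2]{BD}. For a bilinear form $B$ and an integer $m\ge0$ we put
$$\norm{B}_{*,m}=\sup\big\{|B(f,f')|:\ \norm f_{H^m}\le1,\ \norm{f'}_{H^m}\le1\big\},$$
where $f,f'\in C^\infty([0,T]\times\p M)$, $f$ vanishes near $t=0$ and $f'$ vanishes near $t=T$. These norms decrease with $m$. If two metrics induce the same measure on $\p M$, as in \cite{BD}, then for $m\geq1$ the norm of the difference of their forms is at most the $H^1\to L^2$ operator norm used there.

\subsection{Statement of the main results}

\begin{definition}
Let $L(g)$ be the supremum of the lengths of the geodesic segments contained in $M$; they may touch $\p M$. The metric $g$ is \emph{non-trapping} if $L(g)<\infty$.
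\end{definition}

One always has $L(g)\geq2\max_x d_g(x,\p M)$. For a simple metric, $L(g)$ is the diameter.

\begin{theorem}\label{T1}
Let $g$ be non-trapping and $T>L(g)$. Let $m,\ell\geq1$ and $0<\kappa<1$. There is an integer $k$ with the following property. For every $M_0>0$ there is $C>0$ such that
\begin{equation}\label{est1}
\norm{q_1-q_2}_{C^\ell(M)}\le C\norm{\Lambda_{g,q_1}-\Lambda_{g,q_2}}_{*,m}^\kappa
\end{equation}
for all real potentials with $\norm{q_1}_{C^k(M)},\norm{q_2}_{C^k(M)}\le M_0$.
\end{theorem}

\begin{theorem}\label{T2}
Let $\mathscr K$ be a set of pairs $(g,q)$, compact in the $C^\infty$ topology, such that $L(g)<T$ for each of them. Let $m,\ell\ge1$ and $0<\kappa<1$. There are $k$, $\varepsilon>0$ and $C>0$ with the following property. If $(g_1,q_1)$ and $(g_2,q_2)$ are smooth and each lies within $C^k$ distance $\varepsilon$ of $\mathscr K$, then
\begin{equation}\label{est2}
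\norm{\Psi^*g_2-g_1}_{C^\ell(M)}+\norm{\Psi^*q_2-q_1}_{C^\ell(M)}\le C\norm{\Lambda_{g_1,q_1}-\Lambda_{g_2,q_2}}_{*,m}^\kappa
\end{equation}
for some smooth diffeomorphism $\Psi$ of $M$ equal to the identity on $\p M$.
\end{theorem}

\begin{corollary}\label{C1}
The constants in Theorem \ref{T2} can be chosen so that \eqref{est2} holds with $\Psi=\mathrm{Id}$ whenever $g_2$ is conformal to $g_1$.
\end{corollary}

No agreement of the coefficients on $\p M$ is required, and the two pairs need not be close to each other. Theorem \ref{T2} removes the genericity assumption of \cite{SU05} even for simple metrics. Corollary \ref{C1} with $\mathscr K=\{(g,0)\}$ contains \cite[Theorem 2]{BD}, by interpolation.

The next result shows that the range of exponents is optimal and that the geometric hypothesis cannot be deleted. Its second part confirms an expectation stated in \cite{AG}.

\begin{theorem}\label{T3}
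{\rm(i)} For any $(M,g)$, $T$, $k$, $M_0$ and $m\geq1$, estimate \eqref{est1} is false with $\kappa=1$, even with the $L^2$ norm on the left.

{\rm(ii)} There is a compact surface $(M,g)$ with the following property. For every $T$, $k\geq1$ and $M_0$ there are smooth real potentials $q^\pm_\lambda$, $\lambda\in\mathbb N$, supported in a fixed interior compact set, such that $\|q_\lambda^\pm\|_{C^k}\le M_0$ and, as $\lambda\to\infty$,
$$\norm{q^+_\lambda-q^-_\lambda}_{L^2}\geq c\lambda^{-k},\qquad \big\|\Lambda_{g,q^+_\lambda}-\Lambda_{g,q^-_\lambda}\big\|_{*,0}=O(\lambda^{-\infty}).$$
Hence no H\"older estimate holds on this surface.
\end{theorem}

Two limitations should be noted. Our constants come from compactness arguments and are not explicit. Also, \cite[Theorem 1]{BD} works on simple manifolds with an $H^1$ bound on the potentials, while Theorem \ref{T1} needs a number of derivatives that depends on the geometry. We do not know whether an $H^1$ bound is enough on every non-trapping manifold.

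The proof rests on the following observation. A wave of frequency $\lambda$ that travels along a geodesic $\gamma(t)$ and is reflected back at $\gamma(0)$ detects the coefficients there at frequency $2\lambda$. The measurement is corrupted by contributions from the points where $\gamma(t)=\gamma(-t)$, and these need not be of lower order. But $\gamma$ is not closed, so they involve only frequencies at most $(2-c)\lambda$. They can therefore be absorbed in a Sobolev norm of sufficiently negative order.

The microlocal study of singly scattered waves is classical in seismic imaging \cite{Bey,Ra}, as are the artifacts caused by rays meeting twice \cite{NS,St}. We have not seen the absorption argument elsewhere. To identify the kernel of the linearized problem we linearize the boundary control method; a different linearization appears in \cite{OYY}. The passage from the linear to the nonlinear problem follows the scheme of \cite{SU09}.

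Section 2 contains preliminary material. Section 3 proves the high frequency estimate, and Section 4 solves the linearized problem. Sections 5 and 6 treat the potential and the metric. Theorem \ref{T3} is proved in Section 7.

\section{Preliminaries}

Fix $g$ with $L(g)<T$, and put $T_0=T/2$. Since the norms are monotone, we may assume $m\ge3$ and $\ell\geq2$ in Sections 2--6.

Let $\tM$ be the double of $M$. We extend $g$ to $\tM$, and we extend potentials and perturbations of $g$ by a linear operator that is continuous on every $C^k$. Let $M_1$ be $M$ together with a thin closed collar, and let $E=\tM\setminus M_1$. By compactness, the collar can be taken so thin that
\begin{equation}\label{nt}
\text{every geodesic segment contained in $M_1$ has length less than $T$.}
\end{equation}

We write $P=-\Delta_g+q$, $\norm\cdot_s$ for the norm of $H^s(\tM)$, and $\seq{\cdot,\cdot}$ for the bilinear pairing given by $dv_g$. For a source $f$, let $u^f$ and $v^f$ be the solutions of $(\p_t^2+P)u=f$ on $(0,T)\times\tM$ with zero Cauchy data at $t=0$ and at $t=T$ respectively.

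\subsection{The linearized Dirichlet-to-Neumann map}

A perturbation of $(g,q)$ is a pair $z=(\alpha,p)$ consisting of a real symmetric $2$-tensor and a real function. For distributions $z$ on $\tM$ we set $\norm z_s=\norm\alpha_s+\norm p_{s-2}$ and define the symmetric operator
$$Q_zu=\dive(\alpha\nabla u)+\rho u,\qquad \rho=p+\tfrac14\Delta_g\tr\alpha .$$
It determines $z$, and $\norm z_s$ is equivalent to $\norm\alpha_s+\norm\rho_{s-2}$. If $z$ is supported in $M_1$ we put
$$\D(z)=\sup\Big\{\Big|\int_0^T\seq{Q_zu^f,v^{f'}}\,dt\Big|:\ f,f'\in C_c^\infty((0,T)\times E),\ \norm f_{H^m},\norm{f'}_{H^m}\le1\Big\}.$$
Let $\dot\Lambda z$ be the derivative of $\Lambda$ at $(g,q)$ in the direction $z$.

\begin{lemma}\label{lin}
Let $z$ be smooth on $M$, and extend it by zero. Then $\D(z)\le C\|\dot\Lambda z\|_{*,m}$. If $\norm z_{C^1(M)}$ is small, then
\begin{equation}\label{quad}
\big\|\Lambda_{g+\alpha,q+p}-\Lambda_{g,q}-\dot\Lambda z\big\|_{*,m}\le C\norm z_{C^1(M)}^2 .
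\end{equation}
The constants are uniform for metrics near $g$ and potentials bounded in $C^m$.
\end{lemma}

\begin{proof}
Let $\mathcal A(u,v)=\int_0^T\!\int_M(-\p_tu\,\p_tv+\nabla u\cdot\nabla v+quv)\,dv_g\,dt$. A tilde will refer to the coefficients $(g+\alpha,q+p)$. Let $u,\tilde u$ solve \eqref{ibvp}, and let $v$ solve the backward problem for $(g,q)$ with boundary value $f'$.

Green's formula gives $\tilde\Lambda(f,f')=\tilde{\mathcal A}(\tilde u,v)$ and $\Lambda(f,f')=\mathcal A(u,v)=\mathcal A(\tilde u,v)$. Hence
\begin{equation}\label{diff}
(\tilde\Lambda-\Lambda)(f,f')=(\tilde{\mathcal A}-\mathcal A)(\tilde u,v).
\end{equation}
By energy estimates, $\norm{\tilde u-u}_{H^1}\le C\norm z_{C^1}\norm u_{H^2}\le C\norm z_{C^1}\norm f_{H^3}$. This proves \eqref{quad}, with
\begin{multline*}
\dot\Lambda z(f,f')=\int_0^T\!\!\int_M\Big(-\alpha(\nabla u,\nabla v)+puv\\
+\tfrac12\tr\alpha\,\big(-\p_tu\,\p_tv+\nabla u\cdot\nabla v+quv\big)\Big)dv_g\,dt .
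\end{multline*}
The inner bracket equals $\frac12(\Delta_g-\p_t^2)(uv)$, and $uv$ vanishes near $t=0$ and $t=T$. Take for $u,v$ the restrictions to $M$ of waves generated by sources in $E$. The right side is then $\int_0^T\seq{Q_zu,v}\,dt$. The $H^m$ norms of the boundary values of these waves are bounded by those of the sources, which proves the first claim.
\end{proof}

For a vector field $X$, possibly a distribution, write
$$\Lie X=\mathcal L_Xg,\qquad GX=(\Lie X,Xq),\qquad K_X=X+\tfrac12\dive X .$$
The commutator $[K_X,P]$ is real and symmetric. Its principal part is that of $\dive(\Lie X\,\nabla)$, and $[K_X,P]1=Xq+\frac12\Delta_g\dive X$. Therefore
\begin{equation}\label{gauge}
[K_X,P]=Q_{GX}.
\end{equation}
If $X$ is supported in $M_1$, then \eqref{gauge} and two integrations by parts in $t$ give $\D(GX)=0$.

\subsection{Controllability}

We use Tataru's unique continuation theorem \cite{Ta} in the following form; see \cite{KKL,LL}. \emph{Let $q\in L^\infty$. If a solution of $(\p_t^2+P)u=0$ on $(-r,r)\times\tM$ vanishes on $(-r,r)\times V$, with $V$ open, then it vanishes where $|t|+d(x,V)<r$.} Mollification in time extends this from $H^1$ solutions to the weaker ones used below.

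In this subsection $s\geq1$ is an integer and $q\in C^k$, with $k$ large compared with $s$. We write $S(t)=\sin(t\sqrt P)/\sqrt P$ and
$$Wf=u^f(T_0)=\int_0^{T_0}S(T_0-t)f(t)\,dt.$$

\begin{lemma}\label{approx}
Let $V\subset\tM$ be open and $0<r\le T_0$. The closure in $H^s$ of $\{Wf:f\in C_c^\infty((T_0-r,T_0)\times V)\}$ contains $C_c^\infty(\{d(\cdot,V)<r\})$. The same is true in $L^2$ if $q$ is merely bounded.
\end{lemma}

\begin{proof}
If $\psi$ annihilates this set, the odd solution $S(t)\psi$ vanishes on $(-r,r)\times V$. By unique continuation, $\psi=0$ where $d(\cdot,V)<r$. Apply the Hahn--Banach theorem.
\end{proof}

By \eqref{nt} and compactness, there is $\omega_0\in C_c^\infty(E)$ such that every unit speed geodesic meets $\{\omega_0\ne0\}$ at some time in $(-T_0,T_0)$. In particular every point is at distance less than $T_0$ from that set.

\begin{lemma}\label{exact}
The map $f\mapsto W(\omega_0f)$ sends $L^2(0,T_0;H^{s-1})$ onto $H^s$.
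\end{lemma}

\begin{proof}
For $q=0$, the geometric control condition just stated gives the standard estimate \cite{RT,BLR}
$$\norm\psi_{-s}\le C\norm{\omega_0S(t)\psi}_{L^2(-T_0,T_0;H^{1-s})}+C\norm\psi_{-s-1}.$$
By Duhamel's formula, adding $q$ changes $S(t)$ by an operator bounded from $H^{-s-1}$ to $H^{1-s}$, so the estimate persists. Since $S(t)$ is odd, the interval can be replaced by $(0,T_0)$. The map $\psi\mapsto\omega_0S(\cdot)\psi$ is injective by unique continuation, so the compact term can be removed. The result follows by duality.
\end{proof}

\begin{lemma}\label{local}
Let $K:C^\infty(\tM)\to\mathscr D'(\tM)$ be continuous. Suppose that, for all $y\in E$ and $r<T_0$, both $K$ and its transpose map $C_c^\infty(B(y,r))$ to distributions supported in $\overline{B(y,r)}$. Then the Schwartz kernel of $K$ is supported on the diagonal.
\end{lemma}

\begin{proof}
Let $(x,x')$ be in the support of the kernel. The hypothesis gives $d(x',y)=d(x,y)$ for all $y$ in the non-empty open set $\{y\in E:d(x,y)<T_0\}$. Choose such a $y$ different from $x,x'$ and outside their cut loci. The two distance functions have the same value and the same gradient at $y$, so $x=x'$.
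\end{proof}

\section{Geometrical optics solutions and backscattering}

Given an integer $k_0$, call a sequence of smooth pairs $(g_j,q_j)$ \emph{admissible} if $g_j\to g$ in $C^\infty$ and $q_j$ converges in $C^{k_0}$. An estimate is \emph{uniform} if, along any admissible sequence, it holds for all large $j$ with a constant independent of $j$. We usually omit the index $j$.

\begin{prop}\label{HF}
There are integers $N$ and $k_0$, depending only on $(M,g)$, $T$ and $m$, such that the uniform estimate
$$\norm z_{-N}\le C\big(\D(z)+\norm{\dive\alpha}_{-N-1}+\norm z_{-N-1/2}\big)$$
holds for all $z$ supported in $M_1$ with $\norm z_{-N}<\infty$.
\end{prop}

We use the semiclassical calculus \cite{Zw}, with small parameter $h$. All pseudodifferential operators have order zero and compact wave front set. Write $Q=Q_z$ and $F=(\alpha,h^2\rho)$. A quantity is \emph{negligible} if it is at most $C_Rh^R\norm z_{-R}$ for every $R$.

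Only $R=N+1$ will be used. A remainder of given order in the calculus involves a fixed finite number of derivatives of $q$, and this determines $k_0$. Cutoffs are chosen for the limit metric $g$; the conditions imposed on them are open, so they remain valid for $g_j$. The letter $C_0$ denotes constants that depend only on principal symbols, and so \emph{not on $q$ or $N$}.

Let $U(t)=\exp(-it\,\varsigma(h^2P)/h)$, where $\varsigma\in C_c^\infty(\R)$ is real and equals $\sqrt{\,\cdot\,}$ on $[1/4,4]$. For a cutoff $\chi(t)$ and pseudodifferential operators $B_1,B_2$, put
$$S(\chi,B_1,B_2)=\int\chi(t)\,B_2^*U(-t)\,h^2Q\,U(t)B_1\,dt .$$

\subsection{Interaction of two waves over a short time}

\begin{lemma}\label{short}
Let $\eta_1\ne\eta_2$ be unit covectors at a point $y$, and let $\mathcal O$ be a neighbourhood of $(y,\eta_2-\eta_1)$. There are an open interval $I\ni0$ and neighbourhoods $\mathcal O_i$ of $(y,\eta_i)$ with the following property. If $\chi\in C_c^\infty(I)$ is real and $\mathrm{WF}_h(B_i)\subset\mathcal O_i$, then the Hilbert--Schmidt norm satisfies
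$$h^{n-1}\norm{S(\chi,B_1,B_2)}_{HS}^2=(\mathsf NF,F)_{L^2}$$
up to the square of a negligible quantity. Here $\mathsf N$ is a self-adjoint matrix pseudodifferential operator with wave front set in $\mathcal O$. Its principal symbol at $(x,\zeta)$ is the Hermitian form
\begin{equation}\label{symb}
(\alpha,\rho)\longmapsto\int\chi(t)^2\int_{|\xi|=|\eta|,\ \eta-\xi=\zeta}|b_1(t,x,\xi)\,b_2(t,x,\eta)|^2\,|\rho-\alpha(\xi,\eta)|^2\,d\mu\,dt,
\end{equation}
where $b_i(t)$ is the principal symbol of $U(t)B_iU(-t)$ and $d\mu$ is a smooth positive density independent of $q$.
\end{lemma}

\begin{proof}
Use coordinates near $y$ in which $dv_g=dx$, and put $w=(t,x)$. For small $t$ we have the geometrical optics representation \cite[Chapter 10]{Zw}
$$U(t)B_i\phi(x)=(2\pi h)^{-n/2}\int e^{i\varphi(w,\xi)/h}a_i(w,\xi;h)\,\mathcal F_h\phi(\xi)\,d\xi+O(h^\infty).$$
Here $\mathcal F_h$ is the unitary semiclassical Fourier transform, $\p_t\varphi+|d_x\varphi|_g=0$, and $\varphi(0,x,\xi)=x\cdot\xi$. The leading part of $|a_i|$ is a positive multiple of $|b_i(t,x,d_x\varphi)|$.

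We have $\seq{Qu,\bar v}=\seq{\rho,u\bar v}-\seq{\alpha,\nabla u\otimes\nabla\bar v}$. So, up to a negligible error, $\mathcal F_hS\mathcal F_h^{-1}$ has kernel $(2\pi h)^{-n}\mathsf T(\chi F)(\xi,\eta)$, where
$$\mathsf TH(\xi,\eta)=\int e^{i\Phi(w,\xi,\eta)/h}\,c(w,\xi,\eta;h)\cdot H(w)\,dw,\qquad\Phi=\varphi(w,\xi)-\varphi(w,\eta).$$
The leading part of $c\cdot(\alpha,\rho)$ is $a_1\bar a_2\big(\rho-\alpha(d_x\varphi(w,\xi),d_x\varphi(w,\eta))\big)$.

At $t=0$ we have $-d_w\Phi=(|\xi|-|\eta|,\ \eta-\xi)$. The kernel of the differential of this map at $(\xi,\eta)=(\eta_1,\eta_2)$ is $\{(e,e):e\perp\eta_1-\eta_2\}$, which has dimension $n-1$. The map is therefore a submersion from $\R^{2n}$ to $\R^{n+1}$ there.

In the kernel of $\mathsf T^*\mathsf T$, write
$$\Phi(w',\xi,\eta)-\Phi(w,\xi,\eta)=(w-w')\cdot\Theta(w,w',\xi,\eta),$$
with $\Theta=-d_w\Phi$ when $w=w'$. If $I$ and the $\mathcal O_i$ are small, we can use $\Theta$ and $n-1$ further variables as coordinates in place of $(\xi,\eta)$. Integrating out the latter gives $\mathsf T^*\mathsf T=(2\pi h)^{n+1}\mathsf N'$. Here $\mathsf N'$ is a pseudodifferential operator on $\R^{n+1}$, whose principal symbol is the integral of $\bar c\otimes c$ over the fibres of $-d_w\Phi$.

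Finally, $F$ does not depend on $t$. By stationary phase in $t'$ and its dual variable, $(2\pi)^{1-n}(\mathsf N'\chi F,\chi F)=(\mathsf NF,F)$. The principal symbol of $\mathsf N$ is a constant times the integral in $t$ of $\chi^2$ times that of $\mathsf N'$ at time frequency zero. This is \eqref{symb}.
\end{proof}

\subsection{Backscattering along a geodesic}

Let $|D|=(1+\nabla^*\nabla)^{1/2}$ for the limit metric, acting on functions and tensors. We use it to define the Sobolev norms.

\begin{lemma}\label{back}
Let $x_0\in M_1$, and let $\xi_0$ be a unit covector at $x_0$. There are a self-adjoint pseudodifferential operator $\mathsf N$ with non-negative principal symbol and wave front set away from the zero section, and functions $\psi\in C_c^\infty((0,2))$, $\tilde\beta\in C_c^\infty((0,\infty))$, such that
\begin{multline}\label{backest}
(\mathsf NF,F)\le C_0\norm{\psi(h|D|)F}^2+Ch\|\tilde\beta(h|D|)F\|^2\\
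+Ch^{-4m-1}\D(z)^2+C_Rh^{R}\norm z_{-R}^2 .
\end{multline}
At $(x_0,\pm2\xi_0)$, the principal symbol of $\mathsf N$ is positive definite on $\{(\alpha,\rho):\alpha(\xi_0,\cdot)=0\}$.
\end{lemma}

\begin{proof}
\emph{Step 1: geometry.} Let $\gamma$ be the geodesic with initial data $(x_0,\xi_0)$, and let $s_*=\sup\{s\geq0:\gamma([-s,s])\subset M_1\}$. By \eqref{nt}, $s_*<T_0$ and $\gamma$ has no period in $(0,2s_*]$. Choose $s_1\in(s_*,T_0)$ such that $\gamma$ has no period in $(0,2s_1]$. Replacing $\xi_0$ by $-\xi_0$ if necessary, we find $s_0\in(s_*,s_1)$ with $\gamma(-s_0)\in E$.

Suppose that $0<|t|\le s_1$ and $\gamma(t)=\gamma(-t)$. The curves $t\mapsto\gamma(t)$ and $t\mapsto\gamma(-t)$ then meet with velocities $\eta_1=\dot\gamma(t)$ and $\eta_2=-\dot\gamma(-t)$. We claim that
\begin{equation}\label{key}
0<|\eta_1-\eta_2|<2 .
\end{equation}
If $\eta_1=\eta_2$, the two geodesics coincide, which is false at time $0$. If $\eta_1=-\eta_2$, then $2|t|$ is a period of $\gamma$, which was excluded.

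\emph{Step 2: the measurement.} Let $\chi_1(t)$ increase from $0$ to $1$ on a short interval around $-s_0$, contained in $(-s_1,0)$, on which $\gamma\in E$. Put $\chi_2(t)=\chi_1(-t)$ and $\chi=\chi_1\chi_2$.

Let $A_i=\vartheta(h^2P)\mathrm{Op}_h(a_i)$, where $\vartheta\in C_c^\infty((1/4,4))$ equals $1$ near $1$. We take $a_1$ and $a_2$ supported in small neighbourhoods of $(x_0,\xi_0)$ and $(x_0,-\xi_0)$ respectively, and equal to $1$ at these points. For unit vectors $\phi_i\in L^2$, the functions $u_i=U(t)A_i\phi_i$ solve the wave equation exactly. By Egorov's theorem, $u_1$ is concentrated near $\gamma(t)$ and $u_2$ near $\gamma(-t)$.

The source $(\p_t^2+P)(\chi_iu_i)=[\p_t^2,\chi_i]u_i$ is thus, modulo $O(h^\infty)$ in $C^\infty$, compactly supported in $(-T_0,T_0)\times E$. Its $H^m$ norm is $O(h^{-m-1})$. Moreover $\chi_1u_1$ vanishes near $-T_0$ and $\chi_2u_2$ vanishes near $T_0$. After a translation in time, the definition of $\D$ shows that $S=S(\chi,A_1,A_2)$ satisfies
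$$|(S\phi_1,\phi_2)|=h^2\Big|\int\seq{Q(\chi_1u_1),\overline{\chi_2u_2}}\,dt\Big|\le Ch^{-2m}\D(z)+\text{negligible}.$$
The rank of $S$ is $O(h^{-n})$ by Weyl's law. Hence
\begin{equation}\label{meas}
h^{(n-1)/2}\norm S_{HS}\le Ch^{-2m-1/2}\D(z)+\text{negligible}.
\end{equation}

\emph{Step 3: splitting the time interval.} For any $t_*$, the operator $S(\chi',A_1,A_2)$ is unitarily equivalent to $S(\chi'(t_*+\cdot),B_1,B_2)$ with $B_i=U(t_*)A_iU(-t_*)$. To each $t_*\in[-s_1,s_1]$ we attach a small interval around $t_*$, and a smallness requirement on the supports of the $a_i$, as follows.
\begin{itemize}
\item If $\gamma(t_*)\ne\gamma(-t_*)$, we require the two waves to be concentrated in disjoint compact sets during this interval. Since $Q$ is local, the corresponding operator is negligible.
\item If $t_*\ne0$ and $\gamma(t_*)=\gamma(-t_*)$, we apply Lemma \ref{short}. By \eqref{key} we can take $\mathcal O$ relatively compact in $\{0<|\zeta|<2\}$.
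\item If $t_*=0$, we apply Lemma \ref{short} with $\eta_1=\xi_0$ and $\eta_2=-\xi_0$.
\end{itemize}
In the first two cases we take the interval not to contain $0$. Extract a finite cover, and then fix $a_1,a_2$ to meet the finitely many requirements.

A partition of unity gives $S=S_0+\sum_{i\ge1}S_i$, where the cutoff in $S_0$ equals $1$ at $t=0$. Let $\psi\in C_c^\infty((0,2))$ equal $1$ near all the values of $|\zeta|$ that occur in the second case. Lemma \ref{short} bounds $h^{n-1}\norm{S_i}_{HS}^2$, for $i\geq1$, by the first, second and last terms on the right of \eqref{backest}. Together with \eqref{meas}, this proves \eqref{backest} for the operator $\mathsf N$ associated with $S_0$.

\emph{Step 4: ellipticity.} At $\zeta=-2\xi_0$, the domain of integration in \eqref{symb} consists of the pairs $(\xi_0+e,-\xi_0+e)$ with $e\perp\xi_0$. If the form vanishes at $(\alpha,\rho)$, then
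$$\rho+\alpha(\xi_0,\xi_0)-\alpha(e,e)=0\quad\text{for all small }e\perp\xi_0.$$
Combined with $\alpha(\xi_0,\cdot)=0$, this gives $\alpha=0$ and $\rho=0$. Since $F$ is real, we may add to $\mathsf N$ its complex conjugate, which takes care of $\zeta=2\xi_0$.
\end{proof}

\subsection{Proof of Proposition \ref{HF}}

The symbol of $h\dive$ at $\zeta$ is $\alpha\mapsto i\alpha(\zeta,\cdot)$, and $F$ vanishes outside $M_1$. By compactness we can therefore choose finitely many operators from Lemma \ref{back}, and $\omega\in C_c^\infty(E)$, such that the sum of their quadratic forms, of $\|\tilde\beta(h|D|)h\dive\alpha\|^2$ and of $\|\tilde\beta(h|D|)\omega F\|^2$ has positive definite symbol on $\{|\zeta|=2\}$. Here $\tilde\beta$ is enlarged so that it equals $1$ near $2$. Note that $\omega F=0$.

The sharp G\aa rding inequality now gives $\beta\in C_c^\infty((1,3))$ with $\beta(2)=1$, and $\psi\in C_c^\infty((0,2))$, such that
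\begin{multline}\label{dyadic}
\norm{\beta(h|D|)F}^2\le C_0\norm{\psi(h|D|)F}^2+C\|\tilde\beta(h|D|)h\dive\alpha\|^2\\
+Ch\|\tilde\beta(h|D|)F\|^2+Ch^{-4m-1}\D(z)^2+C_Rh^R\norm z_{-R}^2 .
\end{multline}
The functions $\beta,\psi$ and the constant $C_0$ do not depend on $q$ or $R$. Because of the last term, we can arrange that \eqref{dyadic} holds for all $h\le3$. For $h\geq3$ the left side vanishes.

By the spectral theorem,
$$\int_0^\infty\norm{\beta(h|D|)u}^2h^{2\sigma-1}dh=c_\beta(\sigma)\norm u_{-\sigma}^2,\qquad c_\beta(\sigma)=\int_0^\infty\beta(r)^2r^{2\sigma-1}dr,$$
and likewise for $\psi$ and $\tilde\beta$. Since $\beta(2)=1$ and $\psi$ has compact support in $(0,2)$, the ratio $c_\psi(\sigma)/c_\beta(\sigma)$ tends to $0$ as $\sigma\to\infty$. Fix $N\geq2m+1$ such that
$$C_0\,c_\psi(\sigma)\le\tfrac12c_\beta(\sigma)\qquad\text{for }\sigma=N\text{ and }\sigma=N+2 .$$
Take $R=N+1$, multiply \eqref{dyadic} by $h^{2N-1}$, and integrate over $(0,3)$. The term containing $\psi$ is absorbed by the left side, and what remains is the proposition. \qed

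\section{Stability estimate for the linearized problem}

Fix $N$ as in Proposition \ref{HF}, and put $s=N+n+4$. We increase $k_0$ so that it is large compared with $s$.

\subsection{The kernel}

\begin{prop}\label{ker}
Let $q\in C^{k_0}$. Suppose that $z$ is supported in $M_1$, $\norm z_{-N}<\infty$ and $\D(z)=0$. Then $z=GY$ for a distributional vector field $Y$ supported in $M_1$.
\end{prop}

\begin{proof}
The operator $Q=Q_z$ is bounded from $H^s$ to $H^{-s}$. For $f\in C_c^\infty((0,T)\times E)$, let $w^f$ solve $(\p_t^2+P)w^f=-Qu^f$ with zero initial data. Then
$$\int_0^T\seq{w^f,f'}\,dt=-\int_0^T\seq{Qu^f,v^{f'}}\,dt=0$$
for every $f'$ of the same kind. So $w^f=0$ on $(0,T)\times E$.

Next we linearize Blagoveshchenskii's identity. Put
$$I(t,t')=\seq{w^f(t),u^{f'}(t')}+\seq{u^f(t),w^{f'}(t')}.$$
Since $P$ and $Q$ are symmetric,
$$(\p_t^2-\p_{t'}^2)I=\seq{f(t),w^{f'}(t')}-\seq{w^f(t),f'(t')}=0 .$$
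Also $I$ vanishes near $t=0$ and near $t'=0$. Hence $I(T_0,T_0)=0$, that is,
\begin{equation}\label{anti}
\seq{w^f(T_0),Wf'}=-\seq{Wf,w^{f'}(T_0)} .
\end{equation}
By continuity, \eqref{anti} extends to sources in $\omega_0L^2(0,T_0;H^{s-1})$. By Lemma \ref{exact} and the open mapping theorem, there is then a bounded operator $K:H^s\to H^{-s}$ with
$$KWf=w^f(T_0),\qquad K^t=-K .$$
This holds for all the sources considered, and every $K\phi$ vanishes in $E$.

Let $f\in C_c^\infty((0,T_0)\times E)$. Applying the last identity to $\p_t^2f$ gives $-KPWf=-PKWf-QWf$. Such $Wf$ are dense in $H^{s+2}$ by Lemma \ref{approx}, so
$$[K,P]=Q.$$

Let $y\in E$, $r<T_0$, and let $f$ be supported in $(T_0-r,T_0)\times B(y,\epsilon)$ with $\epsilon$ small. Since $Q$ is local, finite speed of propagation shows that $KWf=w^f(T_0)$ is supported in $\overline{B(y,r+\epsilon)}$. By Lemma \ref{approx}, and letting $\epsilon\to0$, $K$ satisfies the hypothesis of Lemma \ref{local}. Its kernel is thus supported on the diagonal. So $K$ is a differential operator of some finite order $d$, with distribution coefficients supported in $M_1$.

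Let $\sigma(x,\xi)$ be its principal symbol, a polynomial in $\xi$. Up to a constant factor, the part of order $d+1$ of $[K,P]$ has symbol $\{|\xi|_g^2,\sigma\}$. If $d\geq2$ this vanishes, because $Q$ has order two. Then $\sigma$ is invariant under the geodesic flow and vanishes over $E$, so $\sigma=0$ by \eqref{nt}. Hence $d\le1$. As $K$ is real and antisymmetric, $K=K_Y$ for some $Y$, and \eqref{gauge} gives $z=GY$.
\end{proof}

\subsection{The estimate in the solenoidal gauge}

\begin{prop}\label{linest}
Let $\theta=1/(4N+9)$. For all $z=(\alpha,p)$ smooth on $M$ with $\dive\alpha=0$ in $M$, we have the uniform estimate
$$\norm z_{L^2(M)}\le C\|\dot\Lambda z\|_{*,m}^{\theta}\norm z_{C^1(M)}^{1-\theta}.$$
\end{prop}

\begin{proof}
Extend $z$ by zero. The extension is no longer solenoidal, so we first change the gauge on $\tM$; compare \cite{SU04}.

Let $M_2$ be $M$ together with a collar slightly thicker than that of $M_1$. Choose $\chi_0\in C_c^\infty(E)$, non-negative and equal to $1$ outside $M_2$. Choose $\chi_1\in C_c^\infty(\operatorname{int}M_1)$ equal to $1$ near $M$. We have $\Lie^*=-2\dive$. The operator $\Lie^*\Lie+\chi_0$ is elliptic and self-adjoint. It is invertible, because a Killing field that vanishes on an open set is zero. Define
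$$X=(\Lie^*\Lie+\chi_0)^{-1}\Lie^*\alpha,\qquad z'=z-GX,\qquad z''=z-G(\chi_1X).$$
Then $\Lie^*\alpha'=\chi_0X$, the perturbation $z''$ is supported in $M_1$, and $\D(z'')=\D(z)$.

\emph{Step 1: control of $X$ outside $M$.} We claim that, for every $\omega\in C_c^\infty(\tM\setminus M)$ and every $\sigma$,
\begin{equation}\label{ext}
\norm{\omega X}_\sigma\le C\norm{\alpha'}_{-N-1}.
\end{equation}
Outside $M_2$ we have $X=\Lie^*\alpha'$, and outside $M$ we have $\Lie X=-\alpha'$. The tensor $\nabla^2X$ is a linear combination of components of $\nabla\Lie X$ and of the curvature applied to $X$. So, with $r$ the collar variable, $\Xi=(X,\nabla X)$ solves a system $\p_r\Xi=A\Xi+B\nabla\alpha'$ with smooth coefficients.

Integrate this system inwards, starting outside $M_2$. Integration in $r$ is locally bounded on Sobolev spaces of any integer order (for negative orders, by duality). This gives \eqref{ext} for $\sigma=-N-3$. Outside $M$, the field $X$ solves the homogeneous elliptic equation $(\Lie^*\Lie+\chi_0)X=0$, and interior regularity gives all $\sigma$.

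\emph{Step 2: a Lipschitz estimate.} We have
$$z''-z'=G((1-\chi_1)X),\qquad \Lie^*\alpha''=\chi_0X+\Lie^*\Lie((1-\chi_1)X).$$
Both are controlled by \eqref{ext}. Proposition \ref{HF}, applied to $z''$, yields
\begin{equation}\label{fred}
\norm{z'}_{-N}\le C\big(\D(z)+\norm{z'}_{-N-1/2}\big).
\end{equation}
We claim that in fact, uniformly,
\begin{equation}\label{lip}
\norm{z'}_{-N}\le C\D(z).
\end{equation}
Otherwise, along a subsequence of an admissible sequence, there are $z_j$ with $\|z'_j\|_{-N}=1$ and $\D_j(z_j)\to0$. Passing to a further subsequence, $z_j'$ converges weakly to some $z'_\infty$, which is non-zero by \eqref{fred}. By \eqref{ext} we may also assume $X_j\to X_\infty$ in $C^\infty(\tM\setminus M)$.

Then $z_j''$ converges weakly to $z''_\infty=z'_\infty+G((1-\chi_1)X_\infty)$. For fixed sources, the waves converge in $C([0,T];H^s)$. So $\D(z_\infty'')=0$ for the limit coefficients, and Proposition \ref{ker} gives $z''_\infty=GY$ with $Y$ supported in $M_1$.

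Thus $z_\infty'=GZ$, where $Z=Y-(1-\chi_1)X_\infty$. Moreover $\Lie^*\Lie Z=\Lie^*\alpha'_\infty=\chi_0X_\infty=-\chi_0Z$. Hence $Z=0$ and $z'_\infty=0$, a contradiction.

\emph{Step 3: return to $M$.} The extension of $z$ by zero is bounded in $H^{1/4}$ by $C\norm z_{C^1(M)}$. By ellipticity, so are $\alpha'$ and $p'$. Interpolating with \eqref{lip} and using Lemma \ref{lin}, we get
\begin{equation}\label{interp}
\norm{\alpha'}_{L^2}+\norm{p'}_{L^2}\le C\|\dot\Lambda z\|_{*,m}^\theta\norm z_{C^1(M)}^{1-\theta}.
\end{equation}
Korn's inequality on the connected domain $\tM\setminus M$, together with \eqref{ext}, gives
$$\norm X_{H^1(\tM\setminus M)}\le C\norm{\Lie X}_{L^2(\tM\setminus M)}+C\norm X_{L^2(\tM\setminus M_2)}\le C\norm{\alpha'}_{L^2}.$$
So there is $X_1\in H^1(M)$ with the same trace as $X$ on $\p M$ and with $\norm{X_1}_{H^1}\le C\norm{\alpha'}_{L^2}$. Since $\dive\alpha=0$ in $M$, the tensor $\alpha$ is orthogonal to $\Lie(X-X_1)$ in $L^2(M)$. Therefore
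$$\norm\alpha_{L^2(M)}^2=(\alpha,\alpha'+\Lie X_1)_{L^2(M)}\le C\norm\alpha_{L^2(M)}\norm{\alpha'}_{L^2}.$$
Finally, $\norm p_{L^2}\le\norm{p'}_{L^2}+C\norm X_{L^2}\le\norm{p'}_{L^2}+C\norm\alpha_{L^2}$. Now apply \eqref{interp}.
\end{proof}

\section{Stability estimate for the electric potential}

\subsection{Preliminary estimates}

\begin{lemma}\label{nonlin}
Given $\ell\geq2$ and $\kappa<1$, there is $k$, depending only on $\ell,\kappa,\theta,n$, with the following property. Let $(g_j,q_j)$ be admissible. Let $z_j=(\alpha_j,p_j)$ be smooth, bounded in $C^k(M)$, and tend to $0$ in $C^\ell(M)$. Assume that
\begin{equation}\label{hyp}
\norm{z_j}_{L^2(M)}\le C\|\dot\Lambda z_j\|_{*,m}^\theta\norm{z_j}_{C^2(M)}^{1-\theta},
\end{equation}
the derivative being taken at $(g_j,q_j)$. Then, for large $j$,
$$\norm{z_j}_{C^\ell}\le C\delta_j^\kappa,\qquad\text{where }\delta_j=\norm{\Lambda_{g_j+\alpha_j,q_j+p_j}-\Lambda_{g_j,q_j}}_{*,m}.$$
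\end{lemma}

\begin{proof}
Put $\epsilon_j=\norm{z_j}_{C^\ell}$, and choose $\eta\in(0,1)$ with $1/(1+\eta)\geq\kappa$. If $k$ is large, interpolation gives $\epsilon_j^{1+\theta\eta}\le C\norm{z_j}_{L^2}$. By \eqref{hyp} and \eqref{quad},
$$\epsilon_j^{1+\theta\eta}\le C(\delta_j+\epsilon_j^2)^\theta\epsilon_j^{1-\theta},\qquad\text{so}\qquad\epsilon_j^{1+\eta}\le C(\delta_j+\epsilon_j^2).$$
The last term is absorbed because $\epsilon_j\to0$.
\end{proof}

We also need uniqueness for potentials of finite smoothness. It follows from the usual boundary control argument \cite{Be}, which we include.

\begin{lemma}\label{uniq}
If $q_1,q_2\in C^{k_0}(M)$ and $\Lambda_{g,q_1}=\Lambda_{g,q_2}$, then $q_1=q_2$.
\end{lemma}

\begin{proof}
Extend $q_1$ to $\tM$, and set $q_2=q_1$ outside $M$. Let $f$ be a source in $E$. Replace $u_1^f$ inside $M$ by the solution of \eqref{ibvp} for $q_2$ with the same boundary value. The normal derivatives match, so the result is $u_2^f$. Thus $u_1^f=u_2^f$ outside $M$.

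It follows that $(\p_t^2-\p_{t'}^2)\seq{u_i^f(t),u_i^{f'}(t')}$ is the same for $i=1,2$. Hence $\seq{W_1f,W_1f'}=\seq{W_2f,W_2f'}$. By Lemma \ref{approx}, the map $W_1f\mapsto W_2f$ extends to a real unitary operator $\mathcal U$ on $L^2(\tM)$.

Finite speed of propagation and Lemma \ref{approx} show that $\mathcal U$ and $\mathcal U^t=\mathcal U^{-1}$ satisfy the hypothesis of Lemma \ref{local}. Being local and unitary, $\mathcal U$ is multiplication by a function $\sigma$ with values $\pm1$. By Lemma \ref{exact}, $1=W_1f$ for some $f\in L^2$. So $\sigma=W_2f\in H^1$, and $\sigma$ is constant.

Applying $W_2=\sigma W_1$ to $\p_t^2f$ gives $(q_1-q_2)W_1f=0$ for all $f\in C_c^\infty((0,T_0)\times E)$. These $W_1f$ are dense, so $q_1=q_2$.
\end{proof}

\subsection{End of the proof of Theorem \ref{T1}}

Take $k>\max(k_0,\ell)$ as in Lemma \ref{nonlin}. This choice does not depend on $M_0$. Suppose that \eqref{est1} fails for some $M_0$. Then there are potentials $q_{1,j},q_{2,j}$, bounded in $C^k$, with
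$$\norm{q_{1,j}-q_{2,j}}_{C^\ell}>j\delta_j^\kappa,\qquad\delta_j=\norm{\Lambda_{g,q_{1,j}}-\Lambda_{g,q_{2,j}}}_{*,m}.$$
By approximation we may take them smooth. Clearly $\delta_j\to0$.

Along a subsequence, both sequences converge in $C^{k-1}$. By \eqref{diff} the limits have the same Dirichlet-to-Neumann map, so they are equal by Lemma \ref{uniq}. The sequence $(g,q_{1,j})$ is admissible, and $z_j=(0,q_{2,j}-q_{1,j})$ tends to $0$ in $C^\ell$. Proposition \ref{linest} gives \eqref{hyp}, and Lemma \ref{nonlin} gives a contradiction. \qed

\section{Stability estimate for the metric and the conformal factor}

We use the following uniqueness theorem \cite{BK}, in the form given in \cite[Theorem 1.1]{KOP}. \emph{Let $(g_1,q_1)$ and $(g_2,q_2)$ be smooth, with $T>2\max_xd_{g_i}(x,\p M)$ for $i=1,2$. If their maps $f\mapsto\p_\nu u$ agree on $(0,T)\times\p M$, then $(g_1,q_1)=\Psi^*(g_2,q_2)$ for a diffeomorphism $\Psi$ fixing $\p M$ pointwise.}

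The theorem also applies when the forms $\Lambda_{g_i,q_i}$ agree. Indeed, for short times and in the hyperbolic region, the form is given by a pseudodifferential operator with principal symbol $\pm i(\tau^2-|\eta|_g^2)^{1/2}d\sigma_g$; see \cite{SY}. This symbol determines the metric of $\p M$, hence $d\sigma_g$.

The next lemma is a version of \cite[Theorem 2.1]{CDS}.

\begin{lemma}\label{slice}
If $g_{1,j}$ and $g_{2,j}$ both tend to $g$ in $C^\infty(M)$, then for large $j$ there are smooth diffeomorphisms $\Psi_j$ fixing $\p M$ pointwise, tending to the identity in $C^\infty$, such that $\dive_{g_{1,j}}(\Psi_j^*g_{2,j}-g_{1,j})=0$.
\end{lemma}

\begin{proof}
If a vector field $Y$ vanishes on $\p M$ and is small in $C^1$, then $e_Y(x)=\exp^g_xY(x)$ is a diffeomorphism of $M$ fixing $\p M$. For each $k$, the map
$$(g',g'',Y)\longmapsto\dive_{g'}(e_Y^*g'')$$
is of class $C^1$ from $C^{k+5}\times C^{k+5}\times\{Y\in C^{k+2,1/2}:Y|_{\p M}=0\}$ to $C^{k,1/2}$, near $(g,g,0)$. It vanishes at that point. Its derivative in $Y$ there is $-\frac12\Lie^*\Lie$ with Dirichlet conditions, which is an isomorphism.

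The implicit function theorem gives solutions $Y_j\to0$ in $C^{k+2}$. By local uniqueness, the solutions obtained for two values of $k$ agree for large $j$. They are smooth by elliptic regularity. Take $\Psi_j=e_{Y_j}$.
\end{proof}

\subsection{End of the proof of Theorem \ref{T2}}

Suppose the statement is false for $k=C=1/\varepsilon=j$, for every $j$, and choose counterexamples $(g_{i,j},q_{i,j})$, $i=1,2$. Along a subsequence they converge in $C^\infty$ to elements $(g_i,q_i)$ of $\mathscr K$. Taking $\Psi=\mathrm{Id}$ shows that the norm $\delta_j$ of the difference of their Dirichlet-to-Neumann maps tends to $0$. So $\Lambda_{g_1,q_1}=\Lambda_{g_2,q_2}$, and $(g_1,q_1)=\Psi^*(g_2,q_2)$ by the uniqueness theorem.

Pull back the second sequence by $\Psi$, and then by the diffeomorphisms of Lemma \ref{slice}. This does not change $\delta_j$. The difference $z_j$ of the two sequences now tends to $0$ in $C^\infty$, and its tensor part is solenoidal for $g_{1,j}$. Apply Proposition \ref{linest} and Lemma \ref{nonlin} with $g=g_1$. They give $\norm{z_j}_{C^\ell}\le C\delta_j^\kappa$ for large $j$, a contradiction. \qed

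\subsection{Proof of Corollary \ref{C1}}

Argue by contradiction in the same way, with $g_{2,j}=c_jg_{1,j}$. The limit diffeomorphism $\Psi$ is now conformal and fixes $\p M$ pointwise, so it is the identity; see \cite{Li}, or use holomorphy when $n=2$. Thus $z_j=((c_j-1)g_{1,j},\,q_{2,j}-q_{1,j})\to0$ in $C^\infty$. It remains to check \eqref{hyp}. We drop the index $j$.

Let $Y$ solve $\Lie^*\Lie Y=\Lie^*\alpha$ in $M$ with $Y|_{\p M}=0$, and put $z^s=z-GY$. Its tensor part $\alpha^s$ is solenoidal. We have $\norm{z^s}_{C^1}\le C\norm z_{C^2}$ by Schauder estimates, and $\dot\Lambda z^s=\dot\Lambda z$ by invariance under the flow of $Y$.

The trace-free part $(\Lie Y)^\circ$ equals $-(\alpha^s)^\circ$. Integration by parts gives
$$\norm{(\Lie Y)^\circ}^2=2\norm{\nabla Y}^2+(2-\tfrac4n)\norm{\dive Y}^2-2\int_M\mathrm{Ric}(Y,Y)\,dv_g .$$
A conformal Killing field that vanishes on $\p M$ is zero \cite[Theorem 1.3]{DS}. By compactness it follows that $\norm Y_{H^1}\le C\norm{(\Lie Y)^\circ}_{L^2}$, uniformly in $j$. Hence $\norm z_{L^2}\le C\norm{z^s}_{L^2}$, and Proposition \ref{linest} applied to $z^s$ gives \eqref{hyp}. \qed

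\section{Proof of Theorem \ref{T3}}

For (i), let $q=c\lambda^{-k}\chi(x)\cos(\lambda x_1)$ in an interior chart, with $\chi$ a cutoff and $c$ small. By \eqref{diff}, $(\Lambda_{g,q}-\Lambda_{g,0})(f,f')=\iint q\,\tilde uv$, where $\tilde u$ and $v$ are bounded in $H^1$. One integration by parts gives $\norm{\Lambda_{g,q}-\Lambda_{g,0}}_{*,1}=O(\lambda^{-k-1})$. But $\norm q_{L^2}$ is of order $\lambda^{-k}$.

For (ii), let $M=[-4,4]\times\R/2\pi\mathbb Z$ and $g=dr^2+b(r)^2d\varphi^2$. Here $b>0$ is smooth, $b=1$ for $|r|\le2$, and $b=1/20$ on the two necks $3\le|r|\le4$. With $0\neq\chi\in C_c^\infty((-1,1))$ real and $c$ small, put
$$q_\lambda^\pm=\pm c\lambda^{-k}V,\qquad V=\chi(r)\cos\big(\zeta\cdot(r,\varphi)\big),\qquad\zeta=\lambda\big(1/\sqrt3,\,1\big).$$
Only the estimate on the Dirichlet-to-Neumann maps needs proof. In this section, negligible means $O(\lambda^{-\infty})$ uniformly in the other frequencies.

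\emph{Step 1: reduction to odd Born terms.} Take the Fourier--Laplace transform in time at $\tau=\sigma-i$, $\sigma\in\R$. By Plancherel's theorem it suffices to estimate the $L^2$ operator norm of the difference of the stationary Dirichlet-to-Neumann maps, uniformly in $\sigma$.

The Dirichlet resolvent $R=(-\Delta_g-\tau^2)^{-1}$ has norm at most $1$. It also satisfies $|\tau|\norm{Rw}+\norm{\nabla Rw}\le C\norm w$. Multiplying the equation by a cutoff times $\p_r\overline{Rw}$ gives $\norm{\p_\nu Rw}_{L^2(\p M)}\le C\norm w$. By duality, solutions of $(-\Delta_g-\tau^2)y=0$ satisfy $\norm y_{L^2(M)}\le C\norm y_{L^2(\p M)}$.

The stationary form for a small potential $q$ differs from the free one by the Born series
$$\sum_{J\geq1}(-1)^{J-1}\int_M y'\,q(Rq)^{J-1}y\,dv_g,$$
where $y,y'$ are the free solutions with the given boundary values. The even terms are the same for $q_\lambda^+$ and $q_\lambda^-$, and the tail $J\geq J_0$ is $O(\lambda^{-kJ_0})$. So it is enough to show that $\int y'V(RV)^{J-1}y$ is negligible for each fixed odd $J$.

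Expand in Fourier series in $\varphi$, and let $R_l$ be the resolvent on the $l$-th mode. Write $V_\pm=\chi(r)e^{\pm i\lambda r/\sqrt3}$. We must bound
\begin{equation}\label{term}
\int y_J\,V_{s_J}R_{l_{J-1}}V_{s_{J-1}}\cdots R_{l_1}V_{s_1}\,y_0\,dr,\qquad s_i=\pm1,\quad l_i=l_{i-1}+s_i\lambda .
\end{equation}
Here $y_0$ and $y_J$ are $L^2$-normalized solutions on $(-4,4)$ of the homogeneous equations for the modes $l_0$ and $l_J$. Since $J$ is odd,
\begin{equation}\label{odd}
|l_J-l_0|\geq\lambda .
\end{equation}

\emph{Step 2: the necks.} Let $l$ be whichever of $l_0,l_J$ has the larger modulus, so that $|l|\geq\lambda/2$. Suppose $|l|\geq|\tau|/10$. On the necks the corresponding solution satisfies $\p_r^2y=(400l^2-\tau^2)y$. Hence $y$ and $\p_ry$ are $O(e^{-c|l|})$ on the middle third of each neck. Cutting off there and applying $R_l$, we see that $y$ is $O(e^{-c|l|})$ in $L^2(-3,3)$. So \eqref{term} is negligible. From now on we assume
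\begin{equation}\label{cone}
|l_0|,|l_J|<|\tau|/10,\qquad\text{and hence }|\tau|\geq5\lambda .
\end{equation}

\emph{Step 3: conservation of momentum.} Let $\mu_i^2=\tau^2-l_i^2$, so that $|\mu_i|\geq1$. Let $R_i^0=(-\p_r^2-\mu_i^2)^{-1}$ on $L^2(\R)$; it is a Fourier multiplier of norm at most $1$. On $L^2(-2,2)$, the bounded symmetric operator $R_{l_i}-R^0_i$ takes values in the two-dimensional space spanned by $e^{\pm i\mu_ir}$. These two exponentials make an angle bounded away from zero, since $|\mu_i|\ge1$.

Consequently \eqref{term} is a sum of a bounded number of products of bounded factors
$$\int e_j\,V_{s_j}R^0_{j-1}\cdots R^0_{i+1}V_{s_{i+1}}\,e_i\,dr .$$
In each product the index intervals $[i,j]$ subdivide $[0,J]$, and each $e_i$ is a multiple of $e^{\pm i\mu_ir}$ bounded in $L^2(-2,2)$.

If $|\operatorname{Im}\mu_i|\geq\lambda^{1/4}$, then $e_i$ is negligible on $[-1,1]$. Otherwise, after a cutoff in $(-1,1)$, its Fourier transform is negligible outside distance $\lambda^{1/2}$ from $\pm\operatorname{Re}\mu_i$. Multiplication by $V_\pm$ shifts frequencies by $\pm\lambda/\sqrt3$ and spreads them by at most $\lambda^{1/2}$, up to negligible errors. The multipliers $R^0$ do not move them.

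So a factor is negligible unless, for some signs, the vectors $\xi=(\pm\operatorname{Re}\mu_i,l_i)$ and $\xi'=(\pm\operatorname{Re}\mu_j,l_j)$ satisfy
\begin{equation}\label{mom}
\xi'=\xi+d\,\zeta+O(\lambda^{1/2}),\qquad|\xi|^2,\ |\xi'|^2=\sigma^2+O(\lambda^{1/2}),
\end{equation}
where $d=s_{i+1}+\dots+s_j$. If $d\ne0$, this implies
\begin{equation}\label{bragg}
2\xi\cdot\zeta+d|\zeta|^2=O(\lambda^{1/2}|\sigma|).
\end{equation}

\emph{Step 4: a reflection group.} Suppose that all the factors in one product satisfy \eqref{mom}, with $\lambda$ large. Some factor has $d\ne0$, by \eqref{odd}. For the first such factor, $l_i=l_0$, so \eqref{cone} gives $|\xi\cdot\zeta|\geq\frac25\lambda|\sigma|$. Then \eqref{bragg} forces $|\sigma|\le C\lambda$.

It now follows from \eqref{mom} and \eqref{bragg} that in each factor, up to $O(\lambda^{1/2})$, either $\xi'=\xi$ or $\xi'$ is the reflection of $\xi$ in $\zeta^\perp$. From one factor to the next, the vector is either unchanged or reflected in $e_r^\perp$, where $e_r=(1,0)$.

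The angle between $\zeta$ and $e_r$ is $\pi/3$, so these two reflections generate a dihedral group of order six. It sends $e_r$ to six distinct unit vectors, spaced by $\pi/3$. By \eqref{cone}, the first and last vectors of the product both lie within angle $\pi/20$ of $\pm e_r$. The group element relating them is therefore the identity or the reflection in $e_r^\perp$. Both preserve the second coordinate, so $l_J-l_0=O(\lambda^{1/2})$. This contradicts \eqref{odd}.

Hence every product contains a negligible factor, and \eqref{term} is negligible. \qed

\end{document}
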